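\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[letterpaper,margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\D{\partial}
\def\eps{\epsilon}
\def\HH{\mathcal H}
\def\NN{\mathcal N}
\def\RR{\mathcal R}
\def\Sp{\mathcal S}
\def\DD{\mathcal D}
\def\EE{\mathcal E}
\def\JJ{\mathcal J}
\def\OO{\mathcal O}
\def\lo{\mathrm{lo}}
\def\hi{\mathrm{hi}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title{Gravity-capillary waves a quarter derivative above scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two dimensional gravity-capillary water waves with large data in $H^{s+\frac12}\times H^s$. The scaling exponent is $s=1$, and solutions were known to exist for $s>2$. We prove a priori bounds and existence for all $s>\frac54$, with uniqueness and continuous dependence, among limits of smooth solutions, at Baire generic data. We also show that for $s<\frac{11}8$ the flow is not Lipschitz, even in weaker Sobolev norms.
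\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the Cauchy problem for a two dimensional incompressible, irrotational fluid whose free surface moves under gravity and surface tension.

At time $t$ the fluid fills the region $\{(x,y)\in\OO : y<\eta(t,x)\}$, where $\OO\subseteq\R^2$ is open and connected. We say that $\eta$ has \emph{depth} $h$ if
\[
\{(x,y): y>\eta(x)-h\}\subseteq\OO .
\]
Nothing else is assumed about the bottom, and $\OO=\R^2$ is the case of deep water. The velocity is the gradient of a harmonic function $\phi$ which satisfies the Neumann condition on the bottom in the variational sense. Let $\psi$ be the trace of $\phi$ on the surface, and let $G(\eta)\psi=(\phi_y-\eta_x\phi_x)|_{y=\eta}$. With gravity and surface tension normalized to one, the equations of Zakharov \cite{Z} and Craig-Sulem \cite{CS} are
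\begin{equation}\label{ww}
\begin{cases}
\eta_t=G(\eta)\psi,\\[1mm]
\displaystyle \psi_t=-\eta+\D_x\Big(\frac{\eta_x}{\sqrt{1+\eta_x^2}}\Big)-\frac12\psi_x^2+\frac12\,\frac{(\eta_x\psi_x+G(\eta)\psi)^2}{1+\eta_x^2}.
\end{cases}
\end{equation}
They are Hamilton's equations for the energy
\[
E=\int \frac12\psi\, G(\eta)\psi+\frac12\eta^2+\Big(\sqrt{1+\eta_x^2}-1\Big)\,dx .
\]

We take data in $\HH^s=H^{s+\frac12}(\R)\times H^s(\R)$. Without gravity and bottom, \eqref{ww} is invariant under
\begin{equation}\label{scaling}
(\eta,\psi)\mapsto\big(\lambda^{-1}\eta,\ \lambda^{-\frac12}\psi\big)(\lambda^{\frac32}t,\lambda x),
\end{equation}
so the critical exponent is $s=1$. The basic question of the low regularity theory is how closely this exponent can be approached.

Alazard-Burq-Zuily \cite{ABZ1} proved well-posedness for $s>\frac52$, where the velocity is Lipschitz. Strichartz estimates were obtained by Christianson-Hur-Staffilani \cite{CHS} and Alazard-Burq-Zuily \cite{ABZ2}. Using estimates of this kind, de Poyferr\'e-Nguyen \cite{PN0,PN} lowered the threshold by $\frac3{20}$, and Nguyen \cite{N} lowered it by $\frac14$. Ai \cite{Ai} obtained a gain of $\frac3{14}$ by a method which gains $\frac37$ in higher dimensions. The exponent called critical in \cite{Ai}, which is $s=2$ here, is the one above which the curvature is bounded. Wan \cite{Wan} reached $s>2$ in deep water using modified energies, under a smallness condition. To our knowledge this is the best previous result, and it is a full derivative above scaling. For pure gravity waves the theory has come much closer to scaling; see Ai-Ifrim-Tataru \cite{AIT} and Ifrim-Pineau-Tataru \cite{IPT}.

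\medskip

Our main theorem constructs solutions a quarter of a derivative above scaling. At this regularity the initial velocity may be unbounded, and the initial curvature need not be a measure. Throughout, \emph{smooth} means $H^\infty$.

\begin{theorem}\label{t:main}
Let $s>\frac54$ and $R,h>0$. Let $\mathbb B\subset\HH^s$ be the open set of data with norm less than $R$ and some depth greater than $h$. There are $T,C>0$, depending only on $s,R,h$, with the following properties.
\begin{enumerate}[i)]
\item Every smooth datum in $\mathbb B$ has a smooth solution on $[0,T]$, with depth $h/2$ and with $\HH^s$ norm at most $C$.

\item If a sequence of smooth data converges in $\mathbb B$, then a subsequence of the solutions converges in $C([0,T];\HH^s)$. The limit solves \eqref{ww} and conserves $E$. We call it a \emph{limit solution}. In particular, every datum in $\mathbb B$ has a limit solution.

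\item Every limit solution satisfies
\begin{equation}\label{strong}
\|(\psi_x,G(\eta)\psi)\|_{L^6([0,T];L^\infty)}+\sup_{x_0}\|\eta_{xx}\|_{L^2([0,T]\times[x_0,x_0+1])}\le C .
\end{equation}
If its datum lies in $\HH^{s'}$ with $s'>s$, then it lies in $C([0,T];\HH^{s'})$.

\item There is a dense $G_\delta$ set $\mathbb G\subset\mathbb B$, containing all smooth data, such that every $X_0\in\mathbb G$ has exactly one limit solution $X$. Limit solutions whose data converge to $X_0$ converge to $X$ in $C([0,T];\HH^s)$.
\end{enumerate}
\end{theorem}

By i), a smooth solution cannot break down while its depth is bounded below and its $\HH^s$ norm is bounded for some $s>\frac54$. By \eqref{strong}, limit solutions are strong solutions: every term in \eqref{ww} is locally square integrable, and the equations hold almost everywhere.

The exponent $\frac54$ is the natural limit for \eqref{strong}. For the system linearized at rest, take a wave packet with frequency $\lambda$, length $\lambda^{-1}$ and unit $\HH^s$ norm. Both norms in \eqref{strong} are then at least of order $\lambda^{\frac54-s}$.

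The earlier well-posedness proofs rest on a Lipschitz bound for differences of solutions in a weaker norm. Our second theorem shows that such bounds fail well above scaling, and in part of the range of Theorem~\ref{t:main}.

\begin{theorem}\label{t:lip}
Let $\OO=\R^2$, $s<\frac{11}8$ and $s'\ge-\frac12$. There are no constants $R,T,C>0$ such that all smooth solutions $X^1,X^2$ of \eqref{ww} with $\|X^j(0)\|_{\HH^s}<R$ satisfy
\begin{equation}\label{lip}
\|X^1(t)-X^2(t)\|_{\HH^{s'}}\le C\|X^1(0)-X^2(0)\|_{\HH^{s'}}
\end{equation}
at all times $t\in[0,T]$ at which both exist.
\end{theorem}

We do not prove uniqueness for every datum in $\HH^s$. We also leave open existence for $1<s\le\frac54$, and our argument does not apply in higher dimensions.

\medskip

The proof of Theorem~\ref{t:main} uses no parametrix and no subdivision of the time interval. We parametrize the surface by arclength, as in Hou-Lowengrub-Shelley \cite{HLS} and Ambrose-Masmoudi \cite{AmM}, so that the dispersive term has constant coefficients. We expand the Dirichlet to Neumann map by testing the velocity against a high power of the Cauchy kernel. This is a localized form of the identity of Ablowitz-Fokas-Musslimani \cite{AFM}, and it needs no smallness. Alinhac's good unknown (see \cite{AM}) and a normal form in the sense of Shatah \cite{Sh} then remove the quadratic terms, apart from a transport term.

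The transport term is kept, and dispersion is measured by interaction Morawetz estimates, which require very little of the transport coefficient. Here we follow the approach of Ifrim-Tataru \cite{IT1,IT2} to one dimensional cubic flows; see also Planchon-Vega \cite{PV}. At frequency $\lambda$ the rescaled data have size $\varepsilon=\lambda^{1-s}$ and must be followed for time $\lambda^{3/2}$. This time is $\varepsilon^{-6}$ when $s=\frac54$. When $s=\frac{11}8$ it is $\varepsilon^{-4}$, the time at which a wave packet feels its own nonlinear phase. Theorem~\ref{t:lip} exploits this phase, as in Christ-Colliander-Tao \cite{CCT1}. For the cubic Schr\"odinger equation, a priori bounds below the threshold of stability were found in \cite{CCT2,KT}.

\medskip

Section~\ref{s:bil} proves bilinear estimates for a model equation with rough transport. Section~\ref{s:arc} introduces the arclength formulation and expands the Dirichlet to Neumann map. Section~\ref{s:nf} reduces \eqref{ww} to the model equation. Theorem~\ref{t:main} is proved in Section~\ref{s:lwp}, and Theorem~\ref{t:lip} in Section~\ref{s:lip}.

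\section{Bilinear estimates}\label{s:bil}

In this section we consider equations of the form
\begin{equation}\label{model}
\big(\D_t+b\,\D+\tfrac12 b_\alpha+i\omega(D)\big)v=F,\qquad \omega(\xi)=|\xi|^{\frac32},\quad \D=\D_\alpha,
\end{equation}
on $[0,T]\times\R$, where $T\le1$ and $b$ is real. All functions are smooth.

\subsection{Notation}
We write $L^pL^q$ for $L^p_tL^q_\alpha$, and $g^y=g(\cdot+y)$. Let $P_{\le M}$ be a smooth, real, even multiplier, equal to $1$ for $|\xi|\le M$ and supported in $|\xi|\le2M$. The frequencies $\lambda,\mu,\nu$ range over $1,2,4,\dots$. We set $P_1=P_{\le1}$, $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ and $g_\lambda=P_\lambda g$.

Following Tao \cite{Tao}, $L$ denotes any operator
\[
L(g_1,\dots,g_n)=\int g_1^{y_1}\cdots g_n^{y_n}\,dm(y)
\]
whose kernel $m$ is a measure of bounded mass. We write $L_\lambda$ if $m$ is also concentrated at scale $\lambda^{-1}$, in the sense that the moments $\int(\lambda|y|)^j\,d|m|$ are bounded for $j\le 6$. By the fundamental theorem of calculus,
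\begin{equation}\label{comm}
L_\lambda(1,\cdot)=0\quad\Longrightarrow\quad L_\lambda(g_1,g_2)=\lambda^{-1}L_\lambda(\D g_1,g_2).
\end{equation}
This costs one moment, which will be harmless.

Fix a small dyadic absolute constant $\eps$. A \emph{cutoff at frequency} $\lambda\ge2$ is a real multiplier $p$ with $|p^{(j)}|\le C_{j,\eps}\lambda^{-j}$, supported within $O(\sqrt\eps\,\lambda)$ of a point $\xi_0$ with $\lambda/2\le|\xi_0|\le2\lambda$. It is \emph{narrow} if it is supported within $\eps\lambda$ of $\xi_0$. A \emph{wave of size $c$ attached to $p$} is a solution of \eqref{model} whose spectrum lies within $100\eps\lambda$ of $\operatorname{supp}p$, and which satisfies
\[
\|v\|_{L^\infty L^2}^2+\|\Re(\bar vF)\|_{L^1L^1}\le c^2 .
\]
We call $b$ its drift. Translates of waves are waves.

\subsection{Interaction estimates}
A wave satisfies
\begin{equation}\label{mass}
\D_t|v|^2+\D\big(b|v|^2+j(v)\big)=2\Re(\bar vF),
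\end{equation}
where $j$ is the Hermitian form with symbol $\omega[\xi_1,\xi_2]=\frac{\omega(\xi_1)-\omega(\xi_2)}{\xi_1-\xi_2}$. Given two waves, differentiate $\iint_{\alpha>\alpha'}|v(\alpha)|^2|v'(\alpha')|^2$ in time. This gives
\begin{equation}\label{inter}
\Big|\JJ(v,v')+\iint(b-b')|vv'|^2\,d\alpha\,dt\Big|\le5c^2c'^2,
\end{equation}
where $\JJ(v,v')=\iint j(v)|v'|^2-|v|^2j(v')\,d\alpha\,dt$.

\begin{proposition}\label{p:trans}
Let $v,v'$ be waves of sizes $c,c'$, attached to narrow cutoffs at frequencies $\lambda\ge\mu$, with $|b|,|b'|\le\eps\lambda^{1/2}$. Then $\|v\|_{L^\infty_\alpha L^2_t}\lesssim\lambda^{-1/4}c$. If $|\xi_0-\xi_0'|\ge\sqrt\eps\,\lambda$, then also
\[
\sup_y\|v\,v'^{\,y}\|_{L^2L^2}\lesssim\lambda^{-\frac14}cc' .
\]
\end{proposition}

\begin{proof}
Expanding the symbol at $\xi_0$, we have $j(v)=\omega'(\xi_0)|v|^2+\eps\lambda^{1/2}L(v,\bar v)$, where the mass of the kernel is bounded independently of $\eps$. The same holds for $v'$. Also $|\omega'(\xi_0)-\omega'(\xi_0')|$ is at least an absolute multiple of $\sqrt\eps\,\lambda^{1/2}$. If $M$ is the supremum to be estimated, then \eqref{inter} and Cauchy-Schwarz give
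\[
\sqrt\eps\,\lambda^{\frac12}M^2\le C\big(c^2c'^2+\eps\lambda^{\frac12}M^2\big),
\]
and we absorb the last term. For the first bound, integrate \eqref{mass} over $[0,T]\times(\alpha_0,\infty)$, take the supremum in $\alpha_0$, and absorb in the same way.
\end{proof}

For waves with nearby frequencies we use the difference of two instances of \eqref{inter}.

\begin{proposition}\label{p:par}
Let $p$ be a cutoff at frequency $\lambda$, and let $q(\xi)=e^{(\xi-\xi_0)/\lambda}$. Let $v$ be a function with spectrum in $\operatorname{supp}p$ and $\|v\|_{L^\infty L^2}\le c$. Suppose that $v_1,v_2$ are waves of size $c$ attached to $p$, with the same drift $b$, and that
\[
\|v_1-v\|_{L^2L^\infty}+\|v_2-qv\|_{L^2L^\infty}\le\lambda^{-\frac14}c,\qquad
\|b\|_{L^4L^\infty}\|v_j\|_{L^4L^\infty}\le\lambda^{\frac14}c .
\]
Then
\[
M:=\sup_y\|\D(v\bar v^y)\|_{L^2L^2}\lesssim\lambda^{\frac34}c^2 .
\]
\end{proposition}

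\begin{proof}
We subtract \eqref{inter} for $(v_1,v_2^y)$ from \eqref{inter} for $(v_2,v_1^y)$.

Let $\xi_1,\dots,\xi_4$ be the frequencies of the four factors in $\JJ$, the second and fourth factors being conjugated. Then $\ell:=\xi_1-\xi_4=\xi_2-\xi_3$. The symbol of $\JJ$ is $\omega[\xi_1,\xi_2]-\omega[\xi_3,\xi_4]$, which is $\ell$ times an average of $\omega''$. Thus $\JJ$ is $\lambda^{-1/2}$ times a superposition of integrals of two products of translates, with one derivative which may be placed on either product.

Replacing $v_1,v_2$ by $v,qv$ changes such a product by $O(\lambda^{-1/4}c^2)$ in $L^2L^2$. Place the derivative on the product containing no error, if there is one. We see that the replacement changes $\JJ$ by $O(\lambda^{-3/4}c^2M+c^4)$.

After the replacement, $\JJ(qv,v^y)-\JJ(v,qv^y)$ has symbol
\[
\big(\omega[\xi_1,\xi_2]-\omega[\xi_3,\xi_4]\big)\big(q(\xi_1)q(\xi_2)-q(\xi_3)q(\xi_4)\big)=2\lambda^{-1}\omega''(\xi_0)\,\ell^2(1+m).
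\]
Here $m$ is smooth at scale $\lambda$ and vanishes when all $\xi_j=\xi_0$. On $(\operatorname{supp}p)^4$ it is therefore given by a kernel of mass $O(\sqrt\eps)$. So this expression is at least
\[
2\lambda^{-1}\omega''(\xi_0)\big(\|\D(v\bar v^y)\|^2_{L^2L^2}-C\sqrt\eps\,M^2\big).
\]

The drift contributes $\iint(b-b^y)\big(|v_2\bar v_1^y|^2-|v_1\bar v_2^y|^2\big)$. Since $q(\xi_1)-q(\xi_4)$ is divisible by $\ell/\lambda$,
\[
\|v_2\bar v_1^y-v_1\bar v_2^y\|_{L^2L^2}\lesssim\lambda^{-1}M+\lambda^{-\frac14}c^2 .
\]
The remaining factor is $O(\lambda^{1/4}c^2)$ in $L^2L^2$. Altogether $\lambda^{-3/2}M^2\lesssim c^4+\lambda^{-3/4}c^2M$.
\end{proof}

\section{The arclength formulation}\label{s:arc}

We use three known facts.
\begin{enumerate}[(F1)]
\item For $s'>\frac52$, data in $\HH^{s'}$ with positive depth have a unique local solution in $C_t\HH^{s'}$. If $s'\ge3$, it continues as long as the $\HH^3$ norm is bounded and the depth is bounded below. See \cite{ABZ1} and \cite[Theorem 1.2]{PN0}.
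\item $G(\eta)$ is symmetric and bounded from $H^\rho$ to $H^{\rho-1}$ for $\frac12\le\rho\le\frac74$, and $\|\nabla\phi\|_{L^2}\lesssim\|\psi\|_{H^{1/2}}$. The constants depend on the depth and on $\|\eta\|_{H^{7/4}}$. See \cite[Section 3]{ABZ3}.
\item For smooth time dependent $(\eta,\psi)$, the function $\phi_t$ is the variational harmonic extension of its trace. This is the shape derivative formula \cite{La,ABZ1}.
\end{enumerate}

\subsection{The equations}
Parametrize the surface of a smooth solution by arclength as $z(t,\alpha)\in\mathbb C$, with $z_\alpha=e^{i\theta}$ and $\Re z-\alpha\to0$ as $\alpha\to-\infty$. Write the velocity on the surface as $(u+iw)e^{i\theta}$. Then $u=\psi_\alpha$ and $w=\NN\psi$, where $\NN=\cos\theta\,G(\eta)$ is symmetric with respect to $d\alpha$.

We have $z_t=(\tau+iw)e^{i\theta}$ with $\tau=\int_{-\infty}^\alpha w\theta_\alpha$. Bernoulli's law says that the trace of $\phi_t$ is
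\[
\Phi=\theta_\alpha-\tfrac12(u^2+w^2)-\Im z .
\]
The function $f=u-iw$ equals $(\phi_x-i\phi_y)z_\alpha$, and $\phi_x-i\phi_y$ is holomorphic. Together with (F3) this gives $f_t=\D((\tau+iw)f)+\D\Phi-i\NN\Phi$. Hence
\begin{align}
\theta_t&=w_\alpha+\tau\theta_\alpha,\label{eq-th}\\
u_t&=\D(\tau u)+\tfrac12\D(w^2-u^2)+\theta_{\alpha\alpha}-\sin\theta,\label{eq-u}\\
w_t&=\D((\tau-u)w)+\NN\Phi.\label{eq-w}
\end{align}

Let $H$ be a multiplier with smooth, odd, imaginary symbol equal to $-i\operatorname{sgn}\xi$ for $|\xi|\ge\frac12$. Let $a$ be a smooth, even, positive multiplier equal to $|\xi|^{1/2}$ for $|\xi|\ge\frac12$. Define
\[
U=u-ia\theta,\qquad \RR=\NN-H\D,\qquad r=\RR\psi=w-Hu .
\]
At high frequency, the leading part of the system is $U_t+i\omega U=0$.

For $s>1$, the change of variables $x\mapsto\alpha$ is bi-Lipschitz, with derivative in $1+H^{s-1/2}$ and with $\alpha-x$ bounded. By the standard composition estimates, bounds and convergence for $(\eta,\psi)$ in $\HH^s$ are equivalent to bounds and convergence for $U$ in $H^{s-1}$ together with $(\eta,\psi)$ in $L^2$, as long as $\eta_x$ stays bounded.

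The heart of Theorem~\ref{t:main} is the following estimate, stated in terms of a frequency envelope \cite{Tao}.

\begin{theorem}\label{t:apriori}
Let $0<\delta<\frac14$, let $k\ge3$ be an integer, and let $R,h>0$. There are $A,T_0>0$ with the following property. Suppose that
\begin{equation}\label{env}
1\le c_1\le R,\qquad 2^{-k}c_\lambda\le c_{2\lambda}\le2^{-\frac14-\delta}c_\lambda .
\end{equation}
Consider a smooth solution on $[0,T]$, $T\le T_0$, whose datum has depth $h$, has $\HH^{5/4}$ norm at most $R$, and satisfies $\|U_\lambda(0)\|_{L^2}\le c_\lambda$. Then
\begin{gather}
\|\eta-\eta(0)\|_{L^\infty L^\infty}\le h/8,\qquad \|\eta_x\|_{L^\infty L^\infty}+\|(\eta,\psi)\|_{L^\infty L^2}\le A,\label{B0}\\
\|U_\lambda\|_{L^\infty L^2}\le Ac_\lambda,\label{B1}\\
\sup_y\|\D(U_\lambda\bar U_\mu^y)\|_{L^2L^2}\le A\lambda^{\frac34}c_\lambda c_\mu,\qquad 2\le\mu\le\lambda.\label{B2}
\end{gather}
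Moreover,
\begin{equation}\label{extra}
\|(U_\lambda,w_\lambda)\|_{L^6L^\infty}\lesssim\lambda^{\frac14}c_\lambda,\qquad \|U_\lambda\|_{L^\infty_\alpha L^2_t}\lesssim\lambda^{-\frac14}c_\lambda .
\end{equation}
\end{theorem}

We argue by continuity in $T$. Until the end of Section~\ref{s:close} we assume \eqref{B0}--\eqref{B2}, and implicit constants may depend on $A,R,h,k,\delta,\eps$.

By \eqref{env}, $\lambda^{-k}\le c_\lambda\lesssim\lambda^{-1/4-\delta}$. In particular $\theta$ is bounded in $H^{3/4}\cap C^{1/4}$, and (F2) applies. Using $\|g\|_{L^\infty}^3\lesssim\|g\|_{L^1}\|\D g\|_{L^2}^2$ with $g=|U_\lambda|^2$, we obtain
\[
\|U_\lambda\|_{L^6L^\infty}\lesssim\lambda^{\frac14}c_\lambda\lesssim\lambda^{-\delta}.
\]

For $1\le n\le4$, we say that $g\in\Sp_n$ if for all $\mu$,
\[
\|g_\mu\|_{L^{6/(n-1)}L^2}+\mu^{-\frac14}\|g_\mu\|_{L^{6/n}L^\infty}\lesssim c_\mu .
\]
Thus $U\in\Sp_1$, and functions in $\Sp_n$ are bounded in $L^{6/n}L^\infty$. The part of a product at frequency $\mu$ contains a factor with frequency $\gtrsim\mu$. Placing the other factors in $L^\infty_\alpha$ shows that
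\begin{equation}\label{prod}
L(\Sp_n,\Sp_m)\subset\Sp_{n+m}.
\end{equation}

We write $Z$ for either of $U,\bar U$, and $Y$ for any of $U,\bar U,r$. The dyadic pieces of $u$, $w$, $f$ and $a\theta$ are then sums of terms $L(Y_\mu)$.

\subsection{The Dirichlet to Neumann map}
Let $P_\mu^+$ be the part of $P_\mu$ at positive frequencies, and let $J_0=4k+8$.

\begin{proposition}\label{p:DN}
For $\mu\ge2$ and $1\le n<J_0$ there are operators $A_{n,\mu}(\theta,f)=P_\mu^+L_\mu(\theta,\dots,\theta,f)$, of degree $n$ in $\theta$, with the following properties.
\begin{enumerate}[i)]
\item Each $\theta$ enters only through an increment $\theta^{y}-\theta^{y'}$. As a form in $i\theta$ and $f$, the operator $A_{n,\mu}$ has a real symbol. Also $A_{1,\mu}(\theta,1)=iP_\mu^+\theta$.
\item Let $\chi$ be smooth and real, and let $f=\D\chi-i\NN\chi$. For $1\le J\le J_0$ and $\gamma\in\{\frac14,\frac12\}$,
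\begin{equation}\label{DN}
\Big\|P^+_\mu f-\sum_{n<J}A_{n,\mu}(\theta,f)\Big\|_{L^2}\lesssim\big(\mu^{-\gamma}(1+\|\theta\|_{C^\gamma})\big)^J\|\chi\|_{H^1}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K=J_0+8$ and $z_*=z(\alpha)+i\mu^{-1}e^{i\theta(\alpha)}$. Set
\[
\Delta=ie^{-i\theta(\alpha)}\big(z(\alpha+y)-z_*\big)=\mu^{-1}+i\int_0^ye^{i(\theta(\alpha+y')-\theta(\alpha))}\,dy' .
\]
By (F2), $\|f\|_{L^2}\lesssim\|\chi\|_{H^1}$. So it suffices to prove \eqref{DN} for large $\mu$. Since the surface is a graph with $C^{1/4}$ slope, $z_*$ then lies above it, and $|\Delta|\approx\mu^{-1}+|y|$.

Let $W=\phi_x-i\phi_y$, where $\phi$ is the harmonic extension of $\chi$. On the surface, $f\,d\alpha=W\,dz$. Apply Stokes' theorem to $W(\zeta)(\zeta-z_*)^{-K}$ times a smooth cutoff to a ball about $z(\alpha)$. We take the radius fixed and small compared to the depth. The area integral, and the boundary integral omitted by the cutoff, are supported at distance $\gtrsim1$ from $z_*$. Therefore
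\begin{equation}\label{cauchy}
\Big\|\int f(\alpha+y)\Delta^{-K}dy\Big\|_{L^2_\alpha}\lesssim\|W\|_{L^2}+\|f\|_{L^2}\lesssim\|\chi\|_{H^1}.
\end{equation}

Let $d=\|\theta\|_{C^\gamma}|y|^\gamma$, and replace $\theta$ by $\sigma\theta$ in the last formula for $\Delta$. Then $\Delta^{-K}$ is holomorphic in the disc $|\sigma|\le1/(5d)$, and is $O((\mu^{-1}+|y|)^{-K})$ there. Its Taylor coefficients $\Gamma_n$ at $\sigma=0$ therefore satisfy
\[
\Big|\Delta^{-K}-\sum_{n<J}\Gamma_n\Big|\lesssim d^J(\mu^{-1}+|y|)^{-K}.
\]
Indeed, for $d\le\frac1{10}$ this is Cauchy's estimate, and for $d\ge\frac1{10}$ each term satisfies the bound separately.

Multiply \eqref{cauchy} by $\mu^{1-K}$. The remainder contributes the right hand side of \eqref{DN}. The term $\Gamma_0=(\mu^{-1}+iy)^{-K}$ contributes $m(D/\mu)f$, where
\[
m(\xi)=2\pi\,\xi_+^{K-1}e^{-\xi}/(K-1)! .
\]
Applying $P_\mu^+m(D/\mu)^{-1}$, we obtain \eqref{DN} with
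\[
A_{n,\mu}(\theta,f)=-P_\mu^+m(D/\mu)^{-1}\mu^{1-K}\int f(\alpha+y)\Gamma_n\,dy .
\]

Each $\Gamma_n$ is a sum of real multiples of $(iy)^l(\mu^{-1}+iy)^{-K-l}$, times averages of products of $n$ increments of $i\theta$. This proves the statements about the kernel and the symbol. Finally,
\[
\Gamma_1=i\,\D_y\Gamma_0\int_0^y(\theta(\alpha+y')-\theta(\alpha))\,dy',
\]
and an integration by parts gives the value of $A_{1,\mu}(\theta,1)$.
\end{proof}

An increment of $\theta_\nu$ over a distance $y$ is $\min(\nu|y|,1)\nu^{-1/2}L(Z_\nu)$. Consequently,
\begin{equation}\label{incr}
\text{each input $\theta_\nu$ in $A_{n,\mu}$ may be replaced by }\ \mu^{-1}\min(\nu,\mu)^{\frac12}Z_\nu .
\end{equation}
Summing in $\nu$, an increment of $\theta$ is $|y|^{1/2}L(Z)$. In particular $\|\theta\|_{C^{1/2}}\lesssim\|U\|_{L^\infty}$.

We now take $\chi=\psi$. Then $f=(u-iHu)-ir$, so $P_\mu^+r=iP_\mu^+f$ for $\mu\ge2$. Define $r_\mu'=2\Re(iA_{1,\mu}(\theta,f))$ and $r_\mu''=2\Re(iA_{2,\mu}(\theta,f))$.

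\begin{corollary}\label{c:r}
We have $r\in\Sp_1$ and $r'_\mu=\mu^{-1/2}P_\mu L(Z,Y)$. For $\mu\ge2$,
\begin{equation}\label{r}
r_\mu\in\mu^{-\frac12}\Sp_2,\qquad r_\mu-r'_\mu\in\mu^{-1}\Sp_3,\qquad r_\mu-r_\mu'-r_\mu''\in\mu^{-\frac32}\Sp_4 .
\end{equation}
The function $\tau$ is bounded and is a bounded multiplier on $H^{\pm1/4}$, uniformly in time. Finally,
\begin{equation}\label{RPhi}
\|P_{\le\lambda}\RR\Phi\|_{L^6L^2}\lesssim\lambda^{\frac34},\qquad \|U_t\|_{L^\infty H^{-2}}\lesssim1 .
\end{equation}
\end{corollary}

\begin{proof}
Use \eqref{DN} with $J=J_0$ and $\gamma=\frac14$, so that the remainder is $O(\mu^{-2}c_\mu)$. In $A_{n,\mu}$, either $f$ or one of the factors $\theta$ has frequency $\gtrsim\mu$. Hence at each time,
\[
\|r_\mu\|_{L^2}\lesssim\mu^{-\frac14}\sum_{\nu\gtrsim\mu}\|f_\nu\|_{L^2}+\mu^{-\frac12}c_\mu\big(1+\|P_{\le\mu}f\|_{L^\infty}\big).
\]
The last term is $O(c_\mu)$ by Bernstein's inequality. The quantity $M=\sup_\mu\|r_\mu\|_{L^2}/c_\mu$ is finite by smoothness. Treating $\mu\le\mu_1$ by (F2), we get $M\lesssim\mu_1^k+\mu_1^{-1/4}M$, and so $M\lesssim1$. It follows that $\|P_{\le\mu}f\|_{L^\infty}\lesssim\mu^{1/4}$, and the same inequality now gives $\|r_\mu\|_{L^2}\lesssim\mu^{-1/4}c_\mu$. Thus $r\in\Sp_1$.

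Next, $A_{n,\mu}(\theta,f)\in\mu^{-j/2}\Sp_{j+1}$ for $1\le j\le\min(n,3)$. To see this, apply \eqref{prod} to $f$ and $j$ of the increments, chosen so that these factors include one with frequency $\gtrsim\mu$. Bound the other increments uniformly. This proves \eqref{r}.

Half-line indicators are multipliers on $H^{1/4}$, so $|\tau|\lesssim\|w\|_{H^{1/4}}\|\theta_\alpha\|_{H^{-1/4}}\lesssim1$. Bernstein's inequality gives $\|P_\mu(w\theta_\alpha)\|_{L^2}\lesssim\mu^{1/2}$, that is, $\|\tau_\mu\|_{L^2}\lesssim\mu^{-1/2}$ for $\mu\ge2$. Therefore
\[
\|P_\mu(\tau g)\|_{L^2}\lesssim\sum_\nu\min(1,\nu/\mu)^{\frac12}\|g_\nu\|_{L^2}.
\]
This gives the multiplier bound on $H^{1/4}$, and by duality on $H^{-1/4}$. The bound for $U_t$ follows from \eqref{eq-th}, \eqref{eq-u} and $H^{1/4}\subset L^4$.

Lastly, \eqref{DN} with $J=1$ and $\gamma=\frac12$, together with the symmetry of $\RR$, gives
\[
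\|P_\nu\RR P_\mu\|_{L^2\to L^2}\lesssim(1+\|U\|_{L^\infty})\min(\nu^{-\frac12}\mu,\ \mu^{-\frac12}\nu).
\]
Since $\|\Phi_\mu\|_{L^2}\lesssim\mu^{1/4}$, summing over $\mu$ and over $\nu\le\lambda$ proves the first bound in \eqref{RPhi}.
\end{proof}

\section{The normal form reduction}\label{s:nf}

In this section we correct a frequency piece of $U$ so that it becomes a wave. Fix a cutoff $p$ at a large frequency $\lambda$. Write $g_\lo=P_{\le\eps\lambda}g$ and $g_\hi=g-g_\lo$, and call the frequencies $\nu\le\eps\lambda$ \emph{low}. Set
\[
b=(u-\tau)_\lo,\qquad \DD_0=\D_t+b\,\D,\qquad \DD=\DD_0+\tfrac12b_\alpha .
\]
By Corollary~\ref{c:r},
\begin{equation}\label{b}
\|b\|_{L^6L^\infty}\lesssim1,\qquad\|b\|_{L^\infty L^\infty}\lesssim\lambda^{\frac14}.
\end{equation}
Below, a coefficient $g$ in an expression $L(\dots,g)$ may depend on the frequencies and on the translation parameters of $L$. This allows sums of coefficients with summable norms.

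\begin{proposition}\label{p:nf}
There is a function $v$, with spectrum within $100\eps\lambda$ of $\operatorname{supp}p$, such that
\begin{equation}\label{v}
v-pU=\sum_{\mu\gtrsim\lambda}\mu^{-\frac12}L(Z_\mu,g),\qquad\|g\|_{L^6L^\infty}+\mu^{-\frac14}\|g\|_{L^\infty L^\infty}\lesssim1,
\end{equation}
and
\begin{equation}\label{flux}
\big\|\Re\big(\bar v\,(\DD+i\omega)v\big)\big\|_{L^1L^1}\lesssim T^{\frac16}c_\lambda^2 .
\end{equation}
\end{proposition}

We note that \eqref{v} implies
\begin{equation}\label{v2}
\|v-pU\|_{L^\infty L^2}+\|v-pU\|_{L^3L^\infty}\lesssim\lambda^{-\frac14}c_\lambda .
\end{equation}

\subsection{Three classes of source terms}
Let $\tilde p$ be a cutoff equal to $1$ within $4\eps\lambda$ of $\operatorname{supp}p$, and supported within $8\eps\lambda$ of it. All source terms below have spectrum within $O(\eps\lambda)$ of $\operatorname{supp}p$. We sort them into three classes.

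A term is \emph{perturbative} if it is $O(c_\lambda)$ in $L^{3/2}L^2$. This includes the terms in $\Sp_4$.

A term is \emph{quadratic} if it has one of the forms
\[
Q_\lo=\sum_{2\le\nu\le\eps\lambda}L(\D Z_\nu,\tilde pZ),\qquad Q_\hi=\lambda\sum_{\mu\approx\mu'\gtrsim\lambda}\tilde pL_\lambda(Z_\mu,Z_{\mu'}).
\]
In $Q_\lo$, the kernel is concentrated at scale $\nu^{-1}$ in the first variable and $\lambda^{-1}$ in the second.

A term is \emph{cubic} if it has the form
\begin{equation}\label{cubic}
\sum_{\mu\gtrsim\lambda}\ \sum_{\nu\le\mu}\nu^{\frac12}L(Y_\mu,Y_\nu,g),\qquad\|g\|_{L^3L^\infty}\lesssim1 .
\end{equation}
When $\lambda/8\le\nu\le\mu\le8\lambda$, we further require the coefficients to be of the following kinds:
\begin{enumerate}[(i)]
\item $g$ has spectrum in $|\xi|\le\lambda/100$;
\item $\|g\|_{L^3L^\infty}\lesssim\lambda^{-1/2}$;
\item $g=Z_{\nu'}$ with $\nu'\approx\lambda$.
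\end{enumerate}

We will use two rules.

\emph{Rule 1.} A trilinear expression in $Y$ is cubic if each dyadic piece has a kernel of mass $O(m^{1/2})$, where $m$ is the middle one of its three frequencies. Indeed, take the lowest frequency factor as $g$. It is of kind (i) if its frequency is low. Otherwise it is of kind (iii) if it is a piece of $Z$, and of kind (ii) by \eqref{r} if it is a piece of $r$.

\emph{Rule 2.} If a term from any of the three classes is given an extra factor $\lambda^{-1/2}Y_\nu$, summed over low $\nu$, then the result is cubic or perturbative. For quadratic terms this follows from Rule 1. For the others, absorb the factor using $\lambda^{-1/2}\sum_\nu\|Y_\nu\|_{L^\infty L^\infty}\lesssim1$. Kinds (i) and (ii) are preserved, because the coefficients of kind (i) that we meet have spectrum of size $O(\eps\lambda)$. Kind (iii) becomes kind (ii).

We write $\equiv$ for equality modulo the three classes.

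\subsection{Proof of Proposition~\ref{p:nf}}

\emph{Step 1.} We first show that
\begin{gather}
L_\lambda(\D Y_\lo,\tilde pY)\equiv0,\qquad \lambda\,\tilde pL_\lambda(Y_\hi,Y_\hi)\equiv0,\label{E1}\\
\sum_\mu\min(1,\mu/\lambda)^{\frac12}\,\tilde pL_\lambda(\tau_\alpha,Z_\mu)\equiv0.\label{E2}
\end{gather}
The same proof will apply with $w$ or $f$ in place of $Y$.

In \eqref{E1}, terms containing $\D Y_1$ are perturbative, and the other terms without $r$ are quadratic. In a term with a factor $r$, replacing that factor by $r'$ gives a perturbative error, by \eqref{r} and \eqref{prod}. The resulting trilinear terms satisfy Rule 1:
\begin{itemize}
\item $L(\D r'_\nu,\tilde pY)$ has mass $\nu^{1/2}$ and $m\gtrsim\nu$;
\item $L(\D Z_\nu,\tilde pr')$ has mass $\nu\lambda^{-1/2}$ and $m\gtrsim\nu$;
\item $\lambda L(Y_\hi,r'_\mu)$ has mass $\lambda\mu^{-1/2}$ and $m\gtrsim\lambda$.
\end{itemize}
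The sums over the frequency of $r'$ are geometric.

In \eqref{E2}, write $\tau_\alpha=\sum_\nu\nu^{1/2}L(w,Z_\nu)$. Rule 1 applies at once if $\nu\lesssim m$. If $\nu\gg m$, then $\nu\approx\lambda$, and the mass is $O(\mu^{1/2})$ with $\mu\le m$.

We now apply these facts to the nonlinear terms in \eqref{eq-th} and \eqref{eq-u}. Split each factor into its low and high parts, and commute the low parts out with \eqref{comm}. We have $\tau_\hi=\lambda^{-1}L_\lambda(\tau_\alpha)$, and $\tau_\mu=\mu^{-1}L_\mu(\tau_\alpha)$ for $\mu\gg\lambda$. This gives
\begin{align}
ap(\tau\theta_\alpha)&\equiv\tau_\lo\,\D ap\theta,\label{N1}\\
\D p(\tau u)&\equiv\tau_\lo\,\D pu+u_\lo\,p\tau_\alpha\equiv\tau_\lo\,\D pu+u_\lo w_\lo\,\D p\theta,\label{N2}\\
\tfrac12\D p(w^2-u^2)&\equiv w_\lo\,\D pw-u_\lo\,\D pu.\label{N3}
\end{align}
The errors in \eqref{N1} and in the first part of \eqref{N2} have the form \eqref{E2}. Those in \eqref{N3} have the form \eqref{E1}. The error in the second part of \eqref{N2} is
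\[
u_\lo\big(\lambda^{-1}L_\lambda(\D w_\lo,\tilde p\theta_\alpha)+p(w_\hi\theta_\alpha)\big),
\]
which satisfies Rule 1.

Next we claim that
\begin{equation}\label{N4}
\D apr\equiv-u_\lo\,\D ap\theta-w_\lo\,\omega p\theta .
\end{equation}
By conjugation we may assume $\xi_0>0$, so that $pr=ipf$. By \eqref{r}, only $A_1$ and $A_2$ need to be considered. By \eqref{incr}, the piece of $\lambda^{3/2}A_2$ with inputs $\theta_\nu,\theta_{\nu'}$ has mass $O(\min(\nu,\nu')^{1/2})$, so this term is cubic. In $A_1(\theta,f)$ we split $f=f_\lo+(u-iHu)_\hi-ir_\hi$.
\begin{itemize}
\item Since $A_{1,\mu}(\theta,1)=iP_\mu^+\theta$, the first part contributes $-f_\lo\,\D ap\theta$ modulo \eqref{E1}. This is the right hand side of \eqref{N4}.
\item The second part has negative frequencies. So $\theta$ must have frequency $\gtrsim\lambda$, and the term is quadratic.
\item In the third part we may replace $r$ by $r'$. The piece with inputs $\theta_\nu$ and $r'_\mu$ has mass $(\lambda/\mu)^{1/2}\min(\nu,\lambda)^{1/2}$, and Rule 1 applies.
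\end{itemize}

Finally, $p\sin\theta$ is perturbative. Indeed, the usual telescoping argument gives
\[
\|P_\mu\sin\theta\|_{L^2}\lesssim\sum_\nu\min(1,\nu/\mu)^{k+1}\|\theta_\nu\|_{L^2}\lesssim\mu^{-\frac12}c_\mu .
\]

\medskip

\emph{Step 2.} We introduce the good unknown $V_p=pU-w_\lo\,p\theta$, and show that
\begin{equation}\label{V}
(\DD+i\omega)V_p\equiv-\beta\,p\theta,\qquad\beta\text{ real},\qquad\|\beta\|_{L^6L^2}\lesssim\lambda^{\frac34}.
\end{equation}

By \eqref{eq-th}, \eqref{N1} and \eqref{N4}, and then by \eqref{comm} and \eqref{E1},
\[
\DD_0\,ap\theta\equiv\omega pu-w_\lo\,\omega p\theta\equiv\omega(pu-w_\lo\,p\theta).
\]
By \eqref{eq-u}, \eqref{N2} and \eqref{N3},
\[
\DD_0\,pu\equiv\D^2p\theta+w_\lo(\D pw+u_\lo\,\D p\theta).
\]
By \eqref{eq-th}, the analogue of \eqref{N1} for $\lambda^{1/2}p$, and Rule 2,
\[
\DD_0(w_\lo\,p\theta)\equiv(\DD_0w_\lo)\,p\theta+w_\lo(\D pw+u_\lo\,\D p\theta).
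\]
The last terms in these two equations cancel when we subtract. They contain cubic expressions which violate Rule 1, and this cancellation is what allows large data.

Put $\beta=\DD_0w_\lo-H\D^2\theta_\lo$. The term $(H\D^2\theta_\lo)\,p\theta$ is quadratic up to a perturbative error. Also $b_\alpha V_p\equiv0$, by \eqref{E1}, \eqref{E2} and Rule 2. This proves the equation in \eqref{V}. By \eqref{eq-w},
\[
\beta=b\,\D w_\lo+\Big[\D((\tau-u)w)-H\D\big(\tfrac12|f|^2+\Im z\big)+\RR\Phi\Big]_\lo .
\]
The bound for $\beta$ follows from \eqref{b}, \eqref{prod} and Corollary~\ref{c:r}.

\medskip

\emph{Step 3.} We remove the quadratic terms from \eqref{V}. In $Q_\lo$, replace $\tilde pU$ by $V_{\tilde p}$, and replace $\tilde p\bar U$ by the conjugate of $V_{\tilde p(-\cdot)}$. By Rule 2 the error is cubic. Write $\tilde V$ for either function.

Since $\omega$ is strictly convex and homogeneous, for every choice of signs we have
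\[
|\omega(\xi_1+\xi_2)\pm\omega(\xi_1)\pm\omega(\xi_2)|\gtrsim\xi_{\min}\,\xi_{\max}^{1/2}.
\]
Here $\xi_{\min}$ and $\xi_{\max}$ are the least and greatest of $|\xi_1|,|\xi_2|,|\xi_1+\xi_2|$. On each dyadic piece, the reciprocal of this resonance function obeys the corresponding symbol bounds, at scale $\xi_{\min}$ in the smallest frequency and $\xi_{\max}$ in the remaining variable. Dividing the symbols of $-Q_\lo$ and $-Q_\hi$ by $i$ times the appropriate resonance function, we obtain
\[
B_\lo=\lambda^{-\frac12}\sum_{2\le\nu\le\eps\lambda}L(Z_\nu,\tilde V),\qquad B_\hi=\sum_{\mu\approx\mu'\gtrsim\lambda}\mu^{-\frac12}\,\tilde pL_\lambda(Z_\mu,Z_{\mu'}).
\]
The kernels are concentrated at the same scales as before. We set $v=V_p+B_\lo+B_\hi$, which satisfies \eqref{v}. We claim that
\begin{equation}\label{veq}
(\DD+i\omega)v=-\beta\,p\theta+\text{cubic terms}+\text{perturbative terms}.
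\end{equation}

Let $\EE$ denote $(\D_t+i\omega)U$ or its conjugate. For $\mu\ge2$ and $\Lambda=128\max(\lambda,\mu)$,
\begin{equation}\label{E}
\EE_\mu=(P_{\le\eps\mu}\tau)\,\D Z_\mu+\mu P_\mu L(Y,Y)+\Lambda^{\frac12}S_\mu+\sum_{\nu>\Lambda}\ \sum_{\nu'\ge\nu/8}\nu^{\frac12}L(Z_\nu,Y_{\nu'},Y),
\end{equation}
where $S_\mu\in\Sp_3$ has frequency $\approx\mu$. Indeed, the terms without $\tau$ fit into the second and third terms by \eqref{r}. As in Step 1, the terms with $\tau$ give the first term plus terms $L(w\theta_\alpha,Z)$ at frequency $\approx\mu$. Splitting $\theta$ at frequency $\Lambda$ places the latter in the last two terms.

By construction,
\[
(\DD+i\omega)B_\hi+Q_\hi=\sum_{\mu\approx\mu'\gtrsim\lambda}\mu^{-\frac12}\tilde pL_\lambda(\EE_\mu,Z_{\mu'})+(b\,\D+\tfrac12b_\alpha)B_\hi .
\]
The last term is cubic, with the coefficient $b$ of kind (i). The four parts of \eqref{E} contribute, in order:
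\begin{itemize}
\item a cubic term with coefficient $P_{\le\eps\mu}\tau$, of kind (i) when $\mu\le8\lambda$;
\item a cubic term, by Rule 1;
\item a perturbative term;
\item a cubic term whose two distinguished frequencies exceed $8\lambda$, with the summable coefficients $\mu^{-1/2}YZ_{\mu'}$.
\end{itemize}

For $B_\lo$ we move the drift onto $\tilde V$ using \eqref{comm}. Then $(\DD+i\omega)B_\lo+Q_\lo$ equals
\[
\lambda^{-\frac12}\sum_\nu\Big[L(\EE_\nu,\tilde V)+bL(\D Z_\nu,\tilde V)+L\big(Z_\nu,(\DD\pm i\omega)\tilde V\big)+L(Z_\nu,b_\alpha,\tilde V)\Big].
\]
In the first two terms, Rule 2 lets us replace $\tilde V$ by $\tilde pZ$. We have $\lambda^{-1/2}\nu\le\nu^{1/2}$. So the second term is cubic, and the first is handled by \eqref{E} in the same four cases as above. In the fourth case, the sum over $\nu$ is absorbed by the factor $\lambda^{-1/2}$. The last two terms are handled by Step 2 for $\tilde p$, together with Rule 2. This leaves only $\lambda^{-1/2}\sum_\nu L(Z_\nu,\beta\,\tilde p\theta)$, which is $O(\lambda^{-1/2}\lambda^{3/4}\lambda^{-1/4}c_\lambda)$ in $L^2L^2$. This proves \eqref{veq}.

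We record two properties of those cubic terms in \eqref{veq} whose three factors are pieces of $Z$ with frequencies in $[\lambda/8,8\lambda]$.

First, \emph{their symbols are purely imaginary}. In terms of $U$ and $\bar U$, the functions $u$, $i\theta$ and $iHu$ have real symbols. By Proposition~\ref{p:DN}, so do the expansions of $iw$ and $\tau$. Hence the expansions of $u_t$ and $i\theta_t$ have imaginary symbols. All our cutoffs are real, so $Q_\lo,Q_\hi$ have imaginary symbols and $B_\lo,B_\hi$ have real ones. The claim follows.

Second, \emph{their kernels have total first moment $O(\lambda^{-1/2}\log\lambda)$}, prefactors included. These kernels have mass $O(\lambda^{1/2})$ and scale $\lambda^{-1}$, unless two of the factors combine to a low frequency $\nu$, in $\D r_\nu'$ or in $\EE_\nu$. In that case the scale is $\nu^{-1}$ and the mass is $O(\nu\lambda^{-1/2})$. For $r'_\nu$ we use here that $\theta_\mu=\mu^{-1/2}L_\mu(Z_\mu)$ with $\mu\approx\lambda$. There are $O(\log\lambda)$ values of $\nu$.

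\medskip

\emph{Step 4.} We prove \eqref{flux}. The perturbative terms contribute $O(T^{1/3}c_\lambda^2)$. The other terms in \eqref{veq} are $O(\lambda^{1/4}c_\lambda)$ in $L^3L^1$, by Cauchy-Schwarz and \eqref{env}. So by \eqref{v2} we may pair them with $pU$ instead of $v$.

Split $U$ smoothly into a \emph{near} part, with spectrum within $\lambda/100$ of $\xi_0$, and a \emph{far} part, with spectrum at distance at least $\lambda/200$ from $\xi_0$. Split $\bar U$ by conjugation. By \eqref{B2}, for $\nu\ge2$,
\begin{equation}\label{far}
\sup_y\|pU\cdot(Z_\nu^{\rm far})^y\|_{L^2L^2}\lesssim\max(\lambda,\nu)^{-\frac14}c_\lambda c_\nu .
\end{equation}

Consider $\beta\,p\theta$. We have $p\theta=\frac i2a^{-1}(pU-p\bar U)$, and $p\bar U$ is far. The symbol of $\Re(i\,\overline{pU}\,a^{-1}pU)$ is a multiple of $a^{-1}(\xi_1)-a^{-1}(\xi_2)$, which is divisible by $\xi_1-\xi_2$. By \eqref{B2} and \eqref{far},
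\[
\|\Re(\overline{pU}\,p\theta)\|_{L^2L^2}\lesssim\lambda^{-\frac34}c_\lambda^2 .
\]
Since $\beta$ is real, this term contributes $O(T^{1/3}c_\lambda^2)$.

Now consider a summand in \eqref{cubic}. It suffices to bound its contribution by $T^{1/6}\nu^{-\delta}c_\lambda c_\mu$, or by $T^{1/6}c_\lambda^2$ when $\mu\approx\nu\approx\lambda$.

If $\nu=1$, or if $Y_\mu$ or $Y_\nu$ is a piece of $r$, then by \eqref{r} the summand is $O(\nu^{-\delta}c_\mu)$ in $L^{3/2}L^2$. So we may assume that both factors are pieces of $Z$. If either is far, pair it with $pU$ by \eqref{far} and place the other in $L^\infty L^2$. This gives
\[
T^{\frac16}\nu^{\frac12}\nu^{-\frac14}c_\lambda c_\mu c_\nu\lesssim T^{\frac16}\nu^{-\delta}c_\lambda c_\mu .
\]

Suppose that both are near. Then $\lambda/8\le\nu\le\mu\le8\lambda$, and their product has frequency close to $0$ or $\pm2\xi_0$. The output is localized close to $\xi_0$, so coefficients of kind (i) contribute nothing. Those of kind (ii) give perturbative terms. For kind (iii), the far part of $g$ is treated by \eqref{far} as above.

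What remains has three near factors, of which exactly one is conjugated. After multiplication by $\overline{pU}$, it is a form in the factors $U,\bar U,U,\bar U$ with symbol $i\,n(\xi_1,\xi_2,\xi_3,\xi_4)$, where $n$ is real by Step 3. Twice its real part has symbol
\[
i\big(n(\xi_1,\xi_2,\xi_3,\xi_4)-n(\xi_2,\xi_1,\xi_4,\xi_3)\big)=(\xi_1-\xi_2)\,n_1+(\xi_3-\xi_4)\,n_2 .
\]
Here $n_1,n_2$ are averages of first derivatives of $n$ composed with linear maps. By Step 3, their kernels have mass $O(\lambda^{-1/2}\log\lambda)$. Use \eqref{B2} for the differentiated pair, and the $L^\infty L^2$ and $L^6L^\infty$ bounds for the other pair. The contribution is at most a constant times
\[
\lambda^{-\frac12}\log\lambda\cdot\lambda^{\frac34}c_\lambda^2\cdot T^{\frac13}\lambda^{\frac14}c_\lambda^2\lesssim T^{\frac13}\lambda^{-2\delta}\log\lambda\cdot c_\lambda^2 .
\]
This completes the proof of Proposition~\ref{p:nf}.\qed

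\section{Rough solutions of the gravity-capillary system}\label{s:lwp}

\subsection{Proof of Theorem~\ref{t:apriori}}\label{s:close}
Here $C_0$ denotes constants which do not depend on $A$. We write $o(1)$ for quantities which tend to zero with $T$, uniformly in the solution and the frequencies, once $A$ is fixed. Let $\lambda_0=T^{-1/(2k+4)}$.

Let $p$ be a cutoff at frequency $\lambda$. If $\lambda>\lambda_0$, let $v_p$ be given by Proposition~\ref{p:nf}. If $\lambda\le\lambda_0$, take $v_p=pU$ and $b=0$. In that case the left hand side of \eqref{flux} is $O(T\lambda^2c_\lambda)=O(T^{1/2}c_\lambda^2)$, by \eqref{RPhi}. In both cases \eqref{mass} and \eqref{v2} show, for small $T$, that $v_p$ is a wave of size $C_0c_\lambda$, and that $\|pU\|_{L^\infty L^2}\le C_0c_\lambda$. By \eqref{b}, the drift is at most $\eps\lambda^{1/2}$. Summing over narrow cutoffs gives \eqref{B1} with constant $C_0$. For $\lambda=1$ we use \eqref{RPhi} directly.

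We turn to \eqref{B2}. For $\lambda\le\lambda_0$, H\"older's inequality bounds its left hand side by
\[
C\,T^{\frac13}\lambda^{\frac54}c_\lambda c_\mu=o(1)\lambda^{\frac34}c_\lambda c_\mu .
\]
For $\lambda>\lambda_0$, split $P_\lambda$ and $P_\mu$ into narrow cutoffs $p$ and $p'$.

Suppose first that $|\xi_0-\xi_0'|\le\sqrt\eps\,\lambda$. Choose a cutoff $p''$ equal to $1$ on both supports. Apply Proposition~\ref{p:par} with $v=p''U$, $v_1=v_{p''}$ and $v_2=v_{qp''}$. Its hypotheses hold with $c=C_0c_\lambda$ for small $T$, by \eqref{b}, \eqref{v2} and H\"older's inequality in time. The conclusion is uniform in translations, so it gives the bound $C_0\lambda^{3/4}c_\lambda c_\mu$ for $\D(pU\,\overline{p'U}^{\,y})$.

Otherwise, Proposition~\ref{p:trans} gives $\|v_pv_{p'}^y\|_{L^2L^2}\le C_0\lambda^{-1/4}c_\lambda c_\mu$. We show that the two errors
\[
(v_p-pU)\,v_{p'}^y,\qquad pU\,(v_{p'}-p'U)^y
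\]
are $o(1)\lambda^{-1/4}c_\lambda c_\mu$ in $L^2L^2$. For the first, this follows from \eqref{v2}, with a factor $T^{1/6}$. The second vanishes unless $\mu>\lambda_0$. In that case expand it by \eqref{v} as a sum over $\nu\gtrsim\mu$. For $\nu\le\lambda/16$, we use \eqref{far} and the uniform bound for $g$, and obtain $O(\mu^{-1/4}\lambda^{-1/4}c_\lambda c_\mu)$. For $\nu>\lambda/16$, we place $Z_\nu$ and $g$ in $L^6L^\infty$, and obtain $O(T^{1/6}\lambda^{-1/4}c_\lambda^2)$. Since $c_\lambda\le c_\mu$, Bernstein's inequality now gives \eqref{B2} with constant $C_0$.

For \eqref{B0}, note that $\theta_t$ and $\psi_t$ are bounded in $H^{-1}$, and $\eta_t$ is bounded in $L^2$. Interpolating with the bounds already known, we find
\[
\|\theta(t)-\theta(0)\|_{L^\infty}+\|\eta(t)-\eta(0)\|_{L^2\cap L^\infty}+\|\psi(t)-\psi(0)\|_{L^2}=o(1).
\]

Choosing $A$ large and then $T_0$ small, we have improved \eqref{B0}--\eqref{B2} by a factor of two. The best constants in these bounds are continuous in $T$, because the solution is smooth and $c_\lambda\ge\lambda^{-k}$. This closes the continuity argument.

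The first bound in \eqref{extra} holds because $U,r\in\Sp_1$. The second follows from Proposition~\ref{p:trans} and \eqref{v2}.\qed

\subsection{Proof of Theorem~\ref{t:main}}

\emph{Step 1.} We begin with smooth data. Choose $0<\delta<\min(s-\frac54,\frac14)$ and $k>s+2$, and define
\[
c_\lambda=\lambda^{-k}+\sum_\mu\min\big\{(\mu/\lambda)^k,(\mu/\lambda)^{\frac14+\delta}\big\}\|U_\mu(0)\|_{L^2}.
\]
This satisfies \eqref{env} after enlarging $R$. By Young's inequality, the map $U(0)\mapsto(\lambda^\rho c_\lambda)$ is Lipschitz from $H^\rho$ to $\ell^2$ whenever $\frac14+\delta<\rho<k$.

Apply Theorem~\ref{t:apriori}, and let $T=T_0$. Taking $\rho=2$ bounds the $\HH^3$ norm, so the solution continues to time $T$ by (F1). Taking $\rho=s-1$ proves i). Summing \eqref{extra} bounds $u,w$ in $L^6L^\infty$ and $\theta_\alpha$ in $L^\infty_\alpha L^2_t$. Since $\alpha-x$ is bounded, this proves \eqref{strong} for smooth solutions.

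\medskip

\emph{Step 2.} Let $X^n=(\eta^n,\psi^n)$ be smooth solutions whose data converge in $\mathbb B$. They are bounded in $L^\infty\HH^s$. By (F2), their time derivatives are bounded in $L^\infty(H^{1/4}\times H^{-1/4})$. So a subsequence converges to some $X=(\eta,\psi)$, locally in $C_t\HH^{5/4}$ and weakly in $\HH^s$ at each time.

Fix $t$. Map the fluid domain of $\eta$ onto that of $\eta^n$ by stretching vertically above the curve $y=\eta(0,x)-h/2$. The pulled back potentials $\phi^n$ solve variational problems on a fixed domain. Their coefficient matrices $M^n$ are uniformly elliptic and converge boundedly and pointwise to the identity. Hence $\nabla\phi^n\rightharpoonup\nabla\phi$ in $L^2$, and $G(\eta^n)\psi^n\rightharpoonup G(\eta)\psi$. This last sequence is bounded in $H^{1/4}$, so it converges in $L^2_{\rm loc}$. Thus $X$ solves \eqref{ww}.

Next we show that $X$ conserves energy. Let $X^\sigma$ be a mollification of $X$ in $x$. Then
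\[
\frac d{dt}E(X^\sigma)=\langle E_\eta(X^\sigma),\eta^\sigma_t\rangle+\langle E_\psi(X^\sigma),\psi^\sigma_t\rangle .
\]
By the argument just given, $E_\eta(X^\sigma)\rightharpoonup-\psi_t$ in $H^{-1/4}$ and $E_\psi(X^\sigma)\rightharpoonup\eta_t$ in $H^{1/4}$. Also $X^\sigma_t\to X_t$ strongly in $H^{1/4}\times H^{-1/4}$. So the right hand side tends boundedly to zero at each time, and $E(X)$ is constant.

\medskip

\emph{Step 3.} We upgrade the convergence. By Step 2, $E(X^n(t))\to E(X(t))$ for each $t$. Each of the three parts of $E$ is lower semicontinuous along the sequence, so each converges. It follows that $\eta^n\to\eta$ in $L^2$ and $(M^n)^{1/2}\nabla\phi^n\to\nabla\phi$ in $L^2$.

By the trace theorem in the strip below the surface, $\psi^n_x$ and $G(\eta^n)\psi^n$ converge in $H^{-1/2}$. By interpolation they converge in $L^2$. Thus the right hand sides of \eqref{ww} converge boundedly in $H^{-1}$ at each time. Integrating and interpolating, $X^n\to X$ in $C_t\HH^{5/4}$, and so $U^n\to U$ in $C_tL^2$.

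The sequences $(\lambda^{s-1}c^n_\lambda)$ converge in $\ell^2$. By \eqref{B1}, the high frequency tails of $U^n$ in $H^{s-1}$ are therefore uniformly small. Hence $U^n\to U$ in $C_tH^{s-1}$, which proves ii).

The bounds \eqref{strong} and \eqref{B1} pass to the limit, the latter with the envelope of the limiting datum. This proves iii) for $s'<k+1$. Larger $s'$ are then covered by (F1).

\medskip

\emph{Step 4.} For $X_0\in\mathbb B$ and $\rho>0$, consider the smooth solutions whose data lie within distance $\rho$ of $X_0$. Let $d(X_0)$ be the limit, as $\rho\to0$, of the diameter of this set in $C([0,T];\HH^s)$. The function $d$ is upper semicontinuous, so $\mathbb G=\{d=0\}$ is a $G_\delta$ set. Both conclusions of iv) hold at its points.

If $X_0$ is smooth, then its limit solutions are smooth by iii), and they coincide by (F1). By the compactness in ii), $d(X_0)=0$. Thus $\mathbb G$ contains the smooth data, and is dense.\qed

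\section{Failure of weak Lipschitz bounds}\label{s:lip}

In this section we prove Theorem~\ref{t:lip}. Suppose that \eqref{lip} holds. After increasing $s$ we may assume that $\frac54<s<\frac{11}8$. After decreasing $T$, Theorem~\ref{t:main} provides the flow $S(t)$, $0\le t\le T$, on smooth data in the ball of radius $R$.

\medskip

\emph{Step 1.} The hypothesis \eqref{lip} controls approximate solutions. Let $X(t)$ be a smooth curve in the ball of radius $R/2$, which solves \eqref{ww} up to a residual $e(t)$. Then
\begin{equation}\label{fan}
\|S(t)X(0)-X(t)\|_{\HH^{s'}}\le C\int_0^t\|e\|_{\HH^{s'}}\,dt' .
\end{equation}
To see this, partition $[0,t]$ by points $t_j$ with spacing $\Delta t$. Apply \eqref{lip} to the data $S(\Delta t)X(t_j)$ and $X(t_{j+1})$, at time $t-t_{j+1}$. Then sum in $j$ and let $\Delta t\to0$.

\medskip

\emph{Step 2.} We construct approximate solutions in the variables rescaled by \eqref{scaling}, in which gravity has coefficient $\lambda^{-2}$. In deep water $G(\eta)$ is analytic near $\eta=0$ in high Sobolev norms. Its Taylor terms are compositions of $\D_x$, $|D|$ and multiplication by $\eta$ \cite{CS,La}:
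\begin{align*}
G(\eta)\psi={}&|D|\psi-\D_x(\eta\psi_x)-|D|(\eta|D|\psi)\\
&+|D|(\eta|D|(\eta|D|\psi))+\tfrac12\D_x^2(\eta^2|D|\psi)+\tfrac12|D|(\eta^2\psi_{xx})+\cdots .
\end{align*}
Consider
\begin{equation}\label{ansatz}
\begin{gathered}
\zeta=\rho\,e^{i(x-t+\rho^2t/16)},\qquad \eta=\Re\big(\zeta-\tfrac14\zeta^2+\tfrac1{16}\zeta^3\big),\\
\psi=\Im\big(|D|^{\frac12}\zeta-\tfrac14\zeta^2+\tfrac1{16}\zeta^3-\tfrac1{16}|\zeta|^2\zeta\big).
\end{gathered}
\end{equation}
For constant $\rho$, substitution shows that \eqref{ansatz} solves the system without gravity up to $O(\rho^4)$. It is the expansion of Crapper's wave \cite{Cr}.

Fix $0<\kappa<\frac{11}8-s$, a large number $K$, and a nonzero $\chi\in C_c^\infty(\R;[0,1])$. We let the amplitude vary slowly:
\[
\rho=\varepsilon\,\chi\Big(\frac{x-\frac32t}{\ell}\Big),\qquad \varepsilon=\lambda^{-\frac34+\kappa},\qquad \ell=\lambda^{\frac34},\qquad 0\le t\le K\varepsilon^{-2}.
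\]
We say that a function is $\mathbf O(M)$ if it is $O_{K,m}(M\ell^{1/2})$ in every $H^m$. On this time interval, $\zeta e^{-i(x-t)}$ is smooth at scale $\ell$. Taylor expansion of $\omega$ at $\xi=1$ gives
\[
(\D_t+i|D|^{\frac32})\zeta=\tfrac i{16}|\zeta|^2\zeta+\mathbf O(\varepsilon\ell^{-2}).
\]
In the terms of degree two and three in $\zeta$, we may drop derivatives of $\rho$ and freeze each multiplier at the relevant harmonic. This costs $\mathbf O(\varepsilon^2\ell^{-1})$. What is left is the computation for constant $\rho$. The terms of higher degree are $\mathbf O(\varepsilon^4)$, and gravity contributes $\mathbf O(\varepsilon\lambda^{-2})$. So the residual is $\mathbf O(\varepsilon^3\lambda^{-\kappa})$.

In the equation for $\psi$, the part of the residual with $|\xi|\le\frac12$ is even $\mathbf O(\varepsilon^4)$. Indeed, the terms of odd degree in $\zeta$ contain only odd harmonics, and the quadratic term $\frac12((|D|\psi)^2-\psi_x^2)$ only couples frequencies of the same sign.

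\medskip

\emph{Step 3.} Return to the original variables, and put $N=\lambda^{s'-1}\varepsilon\ell^{1/2}$. The time interval becomes $[0,t_*]$ with $t_*=K\lambda^{-2\kappa}$. The $\HH^s$ norm of the approximate solution $X$ is $O_K(\lambda^{s-11/8+\kappa})$. Both tend to zero as $\lambda\to\infty$.

Since $s'\ge-\frac12$, the $\HH^{s'}$ norm gives no extra weight to the low frequencies of $\eta$, relative to frequency $\lambda$. It gives extra weight at most $\lambda^{1/2}$ to those of $\psi$. By Step 2,
\[
\int_0^{t_*}\|e\|_{\HH^{s'}}\,dt\le C_K\big(\lambda^{-\kappa}+\lambda^{\frac12}\varepsilon\big)N=o(N).
\]
By \eqref{fan}, $S(t_*)X(0)=X(t_*)+o(N)$ in $\HH^{s'}$.

Let $X'$ be constructed in the same way from $(1+K^{-1})\chi$. Then
\[
\|X(0)-X'(0)\|_{\HH^{s'}}\lesssim K^{-1}N+o(N).
\]
At time $t_*$ the two phases differ by $(2+K^{-1})\chi^2/16$. Hence $\|X(t_*)-X'(t_*)\|_{\HH^{s'}}\gtrsim N$ for large $\lambda$. The implicit constants here do not depend on $K$. Letting $\lambda\to\infty$ in \eqref{lip} gives $K\lesssim C$, which is false for large $K$.\qed

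\end{document}
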